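\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[parfill]{parskip}
\usepackage[margin=1.05in]{geometry}
\usepackage{tikz}

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{figure}{section}

\title{Singular spectrum of the pinwheel tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Conway--Radin pinwheel tilings have purely singular spectrum. Every spectral measure of the translation action on their hull is carried by the circles whose squared radii are rational or Liouville numbers, a set of Hausdorff dimension one. It follows that the diffraction of any pattern-equivariant decoration of a pinwheel tiling is singular continuous away from the origin. This answers, in the negative, the question of whether the pinwheel diffraction has an absolutely continuous component. The proof shows that a definite proportion of each large supertile agrees with a periodic tiling, whose period is an arbitrarily small power of the size of the supertile. This agreement comes from a coalescence theorem for the random walks performed by the orientations of the tiles.
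\end{abstract}
\maketitle

\section*{Introduction}

Much of what is known about an aperiodic tiling is expressed through its \emph{pattern-equivariant} data: weightings of its points or cells which are determined by the surrounding patch to some bounded radius. Taken modulo boundaries, such data describe the cohomology of the tiling space \cite{Kel03, Wal17}. Their Fourier analysis gives the diffraction of the tiling, which is what one observes in an experiment on a quasicrystal. Both theories become harder when the tiles point in infinitely many directions. The standard test case, and the example which motivates finite local complexity up to rigid motion in Walton's study of Euclidean pattern-equivariance \cite{Wal17}, is the family of pinwheel tilings of Conway and Radin \cite{Rad94}.

On the topological side the pinwheel tilings are well understood, their cohomology having been computed by Barge, Diamond, Hunton and Sadun \cite{BDHS10}. Far less has been known about their spectrum. Radin \cite{Rad95} showed that the orientations of the tiles are uniformly distributed. The diffraction is circularly symmetric, and so has no Bragg peak except at the origin; see Moody, Postnikoff and Strungaru \cite{MPS06}. Baake, Frettl\"{o}h and Grimm \cite{BFG07} observed that the control points of the tiles lie on a union of rotated square lattices, and found numerically that the diffraction resembles a powder pattern, with bright rings over a continuous background; see also \cite{GD11}. Whether there is an absolutely continuous component is a problem posed by Grimm in the collection \cite{Adi16}. The renormalisation criteria which exclude such a component for many inflation tilings \cite{BGM19} require finitely many tiles up to translation, and so do not apply.

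In this paper we solve this problem, not just for one decoration of the tiling but for the whole dynamical spectrum. We scale the tiles to have legs of lengths $1$ and $2$, and write characters of the plane as $v \mapsto e^{2\pi i \xi \cdot v}$. Let
\[
\mc{L} := \{\xi \in \R^2 \mid |\xi|^2 \text{ is rational or a Liouville number}\}.
\]
This is a union of circles whose radii form a set of Hausdorff dimension zero. So $\mc{L}$ has Hausdorff dimension one, and in particular has zero area.

{\bf Theorem \ref{thm: main}}
{\sl Let $f$ be a square-integrable function on the hull of the pinwheel tilings. Then its spectral measure $\sigma_f$ is carried by $\mc{L}$. If $f$ has mean zero then $\sigma_f$ vanishes on sets of zero length. So, apart from the constants, the spectrum is purely singular continuous, and of Hausdorff dimension exactly one.}

Circular symmetry forces the dimension to be at least one, so the spectrum is as singular as it could be. The same conclusion follows for the diffraction of every pattern-equivariant decoration (Corollary \ref{cor: diffraction}). We also find that no observable decorrelates at a polynomial rate faster than $|v|^{-1/2}$, the rate supplied by circular symmetry alone (Corollary \ref{cor: decay}).

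The mechanism is as follows. If one follows a random point down through the hierarchy of supertiles, then the orientation of the supertile containing it performs a random walk on $\Z$. If two suitably positioned tilings are laid over each other, the same point drives two such walks. We show that these behave like coalescing random walks: they meet in diffusive time, and once they have met the two tilings soon have exactly the same tile at that point. Now take a supertile of level $N$. Its subtiles of level $\eps N$ have orientations spread over a range of order $\sqrt{N}$, and we enclose most of that range between the orientations of two \emph{periodic} tilings of level $\eps N$. With probability bounded below, the walks of the periodic tilings coalesce, and when they do they trap the walk of the supertile. So a definite proportion of the supertile is periodic, and a definite proportion of every spectral measure lies extremely close to a sparse family of circles.

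That coincidences of tiles lead to almost periodicity is an idea of Dekking \cite{Dek78}, developed for tilings through Solomyak's overlap algorithm \cite{Sol97}. In those settings there are finitely many kinds of overlap and coincidence occurs exponentially quickly, which produces discrete spectrum. Here there are infinitely many, and coincidence is merely recurrent. The main difficulty is that the two walks are far from independent, and may run in parallel for a long time when the angle between the tilings is small. We control this with a rigidity property of a Cantor set inside each tile, together with Baker's theorem on linear forms in logarithms. Our argument does not address whether any individual circle has positive mass.

\subsection*{Organisation of Paper} In Section \ref{sec: pinwheel} we recall the pinwheel tilings and their hull, and introduce lattice tiles. In Section \ref{sec: coincidences} we prove that any two overlapping lattice tiles of the same size have a common descendant. This is made quantitative in Section \ref{sec: coalescence}, where we prove the coalescence theorem. In Section \ref{sec: spectrum} we construct the periodic approximations, prove Theorem \ref{thm: main} and derive its corollaries. Throughout, $C$ denotes a positive constant, which may change from line to line and is absolute unless we say otherwise.

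\section{The Pinwheel Tilings and Their Hull} \label{sec: pinwheel}

\subsection{Tiles and Their Descendants}

We identify the plane with $\C$, and set
\[
\varphi := 2+i, \qquad \lambda := |\varphi| = \sqrt{5}, \qquad \omega := \varphi/\lambda .
\]
Since $\omega^2 = (3+4i)/5$ is not an algebraic integer, $\omega$ is not a root of unity.

A \emph{tile} of \emph{level} $n \in \Z$ is a triangle $[p,e,\chi]$ with vertices $p$, $p+2e$ and $p+\chi i e$, where $|e| = \lambda^n$ and $\chi = \pm 1$. We call $\chi$ its \emph{chirality}, and call the tile \emph{positive} if $\chi = 1$. Each tile is the image of $\Delta := [0,1,1]$ under a unique similarity. Conway's dissection, shown in Figure \ref{fig: dissection}, cuts $\Delta$ into its images under the five similarities
\begin{gather*}
S_1(z) = \frac{2i - i\bar{z}}{\varphi}, \qquad S_2(z) = \frac{i + \bar{z}}{\varphi}, \qquad S_3(z) = \frac{i+z}{\varphi}, \\
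S_4(z) = \frac{2+2i-z}{\varphi}, \qquad S_5(z) = \frac{2+2i+\bar{z}}{\varphi}.
\end{gather*}
The \emph{children} of a tile $h\Delta$, where $h$ is a similarity, are the tiles $hS_j\Delta$. Iterating defines the \emph{descendants} of \emph{depth} $t \geq 0$. We call a point \emph{generic} if it does not lie on an edge of any descendant of the tiles under discussion.

\begin{figure}[h]
\begin{center}
\begin{tikzpicture}[scale=3.2]
\draw (0,0) -- (2,0) -- (0,1) -- cycle;
\draw (0,0) -- (0.4,0.8);
\draw (0.2,0.4) -- (1,0) -- (0.4,0.8);
\draw (1,0) -- (1.2,0.4);
\node at (0.13,0.62) {$1$};
\node at (0.38,0.14) {$2$};
\node at (0.48,0.44) {$3$};
\node at (0.88,0.38) {$4$};
\node at (1.38,0.14) {$5$};
\node[below left] at (0,0) {$0$};
\node[below right] at (2,0) {$2$};
\node[above left] at (0,1) {$i$};
\end{tikzpicture}
\caption{The children $S_j\Delta$ of $\Delta$. Those numbered $3$ and $4$ are positive.}
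\label{fig: dissection}
\end{center}
\end{figure}

Two sets \emph{overlap} if their interiors meet. We fix $C_1 \geq 1$ such that a tile of level $n$, or a square of side $\lambda^n$, overlaps at most $C_1$ members of any family of non-overlapping tiles of level $n$.

\begin{lemma} \label{lem: walk}
Let $z$ be uniformly distributed in a tile, and let $\chi_t(z)$ be the chirality of the descendant of depth $t$ containing $z$. For $t \geq 1$, the sum $M_t := \chi_0 + \cdots + \chi_{t-1}$ satisfies
\[
|\E \chi_t| = 5^{-t}, \qquad \E M_t^2 \leq Ct, \qquad \max_{j} \Prob(M_t = j) \leq C/\sqrt{t}.
\]
\end{lemma}

\begin{proof}
The sequence $(\chi_t)$ is a Markov chain which changes sign with probability $3/5$. So $\E \chi_s\chi_t = (-1/5)^{|t-s|}$, which gives the first two statements. Conditional on the values at even times, the values at odd times are independent, and each takes either sign with probability at least $4/13$. The third statement is then the usual concentration bound for sums of independent variables.
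\end{proof}

\subsection{The Hull and Its Spectrum} \label{subsec: hull}

A \emph{pinwheel tiling} is a tiling $\mf{T}$ of the plane by tiles of level $0$, each finite patch of which consists of descendants of a single tile. With the usual topology these tilings form a compact space $\Omega$, the \emph{Euclidean hull}, on which all isometries of the plane act. We use two standard facts, for which see \cite{Rad94, Rad95} and also \cite{HRS05, FR14}.
\begin{enumerate}
\item For each $n \geq 0$, every $\mf{T} \in \Omega$ is the subdivision of a unique tiling $\mf{T}_n$ with $\lambda^{-n}\mf{T}_n \in \Omega$. The map $\mf{T} \mapsto \mf{T}_n$ is continuous.
\item There is a unique translation invariant probability measure $\mu$ on $\Omega$.
\end{enumerate}
By uniqueness, $\mu$ is invariant under all isometries, and $\mf{T} \mapsto \mf{T}_n$ commutes with them.

Write $\Delta_n := \lambda^n \Delta$. Almost surely a single tile $\pi_n(\mf{T})$ of $\mf{T}_n$ contains the origin, and we may write it uniquely as
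\begin{equation} \label{eq: coordinates}
\pi_n(\mf{T}) = g(\Delta_n - z), \qquad z \in \Delta_n, \ g \in \mathrm{O}(2).
\end{equation}
The pair $(z,g)$ is uniformly distributed on $\Delta_n \times \mathrm{O}(2)$, because the intensity of the tiles of $\mf{T}_n$ is an invariant measure on the isometry group, and hence a Haar measure. The tile $\pi_n$ determines $\pi_k$ for $k \leq n$, and it contains any given disc with probability tending to one as $n \to \infty$. So the functions $F(\pi_k(\mf{T}))$, with $k \geq 0$ and $F$ bounded and measurable, are dense in $L^2(\Omega,\mu)$.

Translations act unitarily by $(U_v f)(\mf{T}) := f(\mf{T}-v)$. We denote the associated projection-valued measure on the plane by $E$. The \emph{spectral measure} of $f$ is $\sigma_f(B) := \|E(B)f\|^2$, and it satisfies
\[
\langle U_v f, f\rangle = \int e^{2\pi i \xi \cdot v} \, d\sigma_f(\xi).
\]

\subsection{Lattice Tiles}

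For $a,b \in \Z$ we have $\varphi^a \bar{\varphi}^b = \lambda^{a+b}\omega^{a-b}$. We write $i^\Z$ for $\{\pm 1, \pm i\}$.

\begin{definition}
A tile $[p,e,\chi]$ is a \emph{lattice tile} if $e \in \varphi^a\bar{\varphi}^b\, i^\Z$ for some $a,b \in \Z$, and $p \in e\Z[i]$. Its level is $a+b$, and we call $m := a-b$ its \emph{index}.
\end{definition}

The index is well defined, since $\omega$ is not a root of unity. Lattice tiles of the same level have indices of the same parity, and if their indices are equal then so are their lattices $e\Z[i]$.

\begin{lemma} \label{lem: lattice}
The children of a lattice tile of index $m$ and chirality $\chi$ are lattice tiles of index $m - \chi$. If two lattice tiles have a pair of parallel edges, then their indices differ by at most $2$.
\end{lemma}

\begin{proof}
By the formulas for the $S_j$, each child $[p',e',\chi']$ of $[p,e,1]$ has $e' \in e\varphi^{-1} i^\Z$ and $p' \in p + e'\Z[i]$. Since $e\Z[i] \subseteq e'\Z[i]$, the child is a lattice tile. For $[p,e,-1]$ the same holds with $\bar{\varphi}$ in place of $\varphi$. Finally, the legs of a lattice tile have directions in $\omega^m i^\Z$, and its hypotenuse has direction in $\omega^{m-\chi}i^\Z$.
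\end{proof}

\section{Coincidences} \label{sec: coincidences}

Let $\tau$ and $\tau'$ be overlapping tiles of the same level. For generic $z \in \tau \cap \tau'$, let $\chi_s(z)$ and $\chi'_s(z)$ be the chiralities of their descendants of depth $s$ containing $z$. The \emph{drift} of the pair is
\[
W_t(z) := \sum_{s=0}^{t-1} \big(\chi_s(z) - \chi'_s(z)\big).
\]
It starts at $W_0 = 0$ and has steps in $\{0,\pm 2\}$. For lattice tiles, the difference of the indices at depth $t$ is the initial difference minus $W_t(z)$.

\subsection{A Rigid Cantor Set}

Our first lemma concerns tiles in arbitrary relative position.

\begin{lemma} \label{lem: rigidity}
Let $\tau$ and $\tau'$ be overlapping tiles of the same level. If $W_t(z)$ is bounded above, uniformly in $t$ and in generic $z \in \tau \cap \tau'$, then $\tau$ and $\tau'$ have a common descendant.
\end{lemma}

\begin{proof}
Let $c := (7+4i)/10$ be the centre of the rectangle $S_3\Delta \cup S_4\Delta$, and let $d := S_3(c) - c \neq 0$. Then $S_3(z) - c = c - S_4(z) = d + \varphi^{-1}(z-c)$. So the attractor of $S_3$ and $S_4$ is
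\[
\mc{C} = \Big\{ c + d\sum_{j \geq 0} \pm \varphi^{-j} \Big\}.
\]
It is centrally symmetric about $c$, and is not contained in a line. As $\sum_{j \geq 1}\lambda^{-j} < 1$, its two \emph{halves} $S_3\mc{C}$ and $S_4\mc{C}$ are at a positive distance $\gamma$ from each other.

For a positive tile $\pi = [p,e,1]$, put $\mc{C}(\pi) := p + e\mc{C}$. This is the set of points lying in an infinite chain of positive tiles which begins with $\pi$, each being a child of the last. The sets $\mc{C}(\pi_1)$, for tiles $\pi_1$ in such chains, are the \emph{cylinders} of $\mc{C}(\pi)$. We claim:

\emph{$(*)$ If $\pi$ and $\pi'$ are positive and $\mc{C}(\pi) \subseteq \mc{C}(\pi')$, then $\mc{C}(\pi)$ is a cylinder of $\mc{C}(\pi')$.}

Any two points of $\mc{C}(\pi)$ are joined within it by a finite sequence of steps of length at most $\gamma|e|$. Indeed, this holds for its very small cylinders, and it passes from the two halves of a cylinder to their union. On the other hand, distinct cylinders of $\mc{C}(\pi')$ of the same level as $\pi$ are at distance at least $\lambda\gamma|e|$. So $\mc{C}(\pi)$ lies in one of them. A compact set is not isometric to a proper subset of itself, and $(*)$ follows.

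Now choose a positive descendant $\pi$ of $\tau$, of depth $s_0$ say, lying in the interior of $\tau \cap \tau'$. No cylinder of $\mc{C}(\pi)$ lies in a line, so by Baire's theorem generic points are dense in $\mc{C}(\pi)$. At such a point $\chi_s(z) = 1$ for all $s \geq s_0$, so $W_t(z)$ is non-decreasing for $t \geq s_0$. Choose a generic $z_0 \in \mc{C}(\pi)$ and $t \geq s_0$ which maximise $W_t(z_0)$, and let $\pi'$ be the descendant of $\tau'$ of depth $t$ containing $z_0$.

Every generic $z \in \mc{C}(\pi)$ close to $z_0$ has $W_t(z) = W_t(z_0)$. By maximality it has $\chi'_s(z) = 1$ for all $s \geq t$. So $\pi'$ is positive and $z \in \mc{C}(\pi')$. Taking closures, some small cylinder of $\mc{C}(\pi)$ lies in $\mc{C}(\pi')$. By $(*)$ there are positive descendants $[p,e,1]$ of $\tau$ and $[p',e',1]$ of $\tau'$ with $p + e\mc{C} = p' + e'\mc{C}$.

By $(*)$ again, these two sets have the same halves. Comparing the centres of the halves gives $\{p + e(c \pm d)\} = \{p' + e'(c \pm d)\}$. Hence $e' = \pm e$ and $p'+e'c = p+ec$. So the two tiles are either equal or differ by the half-turn about $p+ec$. That half-turn exchanges the two positive children of $[p,e,1]$, so in either case the tiles have a common child.
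\end{proof}

\subsection{Overlaps of Lattice Tiles}

\begin{proposition} \label{prop: coincidence}
Any two overlapping lattice tiles of the same level have a common descendant.
\end{proposition}

\begin{proof}
Suppose that $\tau$ and $\tau'$ have none. By Lemma \ref{lem: rigidity}, applied in both orders, the drift is unbounded above and below, so it takes every even value. After passing to overlapping descendants, we may therefore assume that $\tau$ and $\tau'$ have the same index, and so the same lattice.

Call the short leg of a tile, and each half of its long leg, a \emph{unit segment} of the tile. From Figure \ref{fig: dissection}, each unit segment of a tile is the hypotenuse of a child, and the hypotenuse of a tile is divided into five unit segments of children. So each unit segment is divided into five unit segments of descendants of depth two.

We first find descendants of $\tau$ and $\tau'$ which share a unit segment and lie on the same side of it. The convex polygon $\tau \cap \tau'$ has at least three sides, so one of its sides lies in a leg, say of $\tau'$. Apply the similarity taking $\tau$ to $\Delta$, which takes the common lattice to $\Z[i]$. If the side lies in the boundary of $\Delta$, then it lies in a leg of $\Delta$, and $\tau$ and $\tau'$ themselves will do. Otherwise it passes through the interior of $\Delta$. It must then lie on the line $\operatorname{Re} z = 1$, so $[1,1+i]$ is a unit segment of $\tau'$. The tiles $S_4\Delta$ and $S_5\Delta$ lie on opposite sides of their common short leg $[1, (6+2i)/5]$, and a direct calculation gives
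\[
S_4S_2S_3\big(\big[1,\tfrac{6+2i}{5}\big]\big) = \big[1 + \tfrac{10}{25}i,\ 1 + \tfrac{11}{25}i\big].
\]
So this segment is a unit segment of descendants of $\tau$ of depth four on both of its sides. It is also a unit segment of a descendant of $\tau'$ of depth four, as required.

Passing to children, we obtain descendants of $\tau$ and $\tau'$ with the same hypotenuse, lying on the same side of it. Orient each hypotenuse towards the sharpest vertex of its tile; a tile is determined by its oriented hypotenuse and the side on which it lies. As hypotenuses of children, the short leg of a tile points towards the right angle and both halves of the long leg point away from it. So in two steps an oriented hypotenuse is divided into five according to the rule
\[
\rightarrow \ \ \longmapsto \ \ \rightarrow\,\leftarrow\,\leftarrow\,\rightarrow\,\rightarrow, \qquad\qquad \leftarrow \ \ \longmapsto \ \ \leftarrow\,\leftarrow\,\rightarrow\,\rightarrow\,\leftarrow .
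\]
The two words agree in their second letter. So there is a common descendant, a contradiction.
\end{proof}

\section{Coalescence of Orientations} \label{sec: coalescence}

\subsection{The Index Martingale}

For even $n$, a \emph{grid square of level $n$} is a square of side $\lambda^n = 5^{n/2}$ with vertices in $5^{n/2}\Z[i]$. It is a union of $25$ grid squares of level $n-2$. A \emph{patch over} such a square $Q$ is a family of non-overlapping lattice tiles of level $n$ which covers $Q$. Its descendants form a patch over each smaller grid square in $Q$.

In this section $z$ is uniformly distributed in $Q$. For $\ell \leq n$ we write $\tau_\ell(z)$ for the descendant of level $\ell$ containing $z$, and $m_\ell(z)$ for its index.

\begin{lemma} \label{lem: mean index}
The limit $\overline{m}(Q) := \lim_{\ell \to -\infty} \E m_\ell$ exists, and $|\overline{m}(Q) - m_n(z)| \leq C$ for all generic $z \in Q$.
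\end{lemma}

\begin{proof}
At most $C_1$ tiles of the patch overlap $Q$, and any two of them are joined by a chain of such tiles in which neighbours share a segment. By Lemma \ref{lem: lattice}, $m_n$ varies by at most $2C_1$ on $Q$.

Next, $\E m_{\ell} - \E m_{\ell-1}$ is the mean chirality of $\tau_\ell(z)$. Put $t = n - \ell$, and consider the descendants of depth $\lfloor t/2 \rfloor$. Those meeting the boundary of $Q$ cover a proportion at most $C\lambda^{-t/2}$ of $Q$. On each of the others, the mean is at most $5^{-t/2}$ in modulus by Lemma \ref{lem: walk}. These bounds are summable in $t$.
\end{proof}

Now take two patches over $Q$, and use primes for the second. Let $Q_t(z)$ be the grid square of level $n-2t$ containing $z$, and define
\[
D_\ell(z) := m_\ell(z) - m'_\ell(z), \qquad X_t(z) := \overline{m}(Q_t(z)) - \overline{m}'(Q_t(z)).
\]
Since $\overline{m}$ is a limit of averages, $(X_t)$ is a martingale for the filtration by grid squares. By Lemma \ref{lem: mean index} there is an absolute constant $K \in \mathbb{N}$ such that
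\begin{equation} \label{eq: X and D}
|X_t - D_\ell| \leq K \quad \text{whenever } \ell \leq n \text{ and } |\ell - (n-2t)| \leq 2.
\end{equation}
In particular $|X_{t+1} - X_t| \leq 2K$. Conditional on $Q_t(z)$, the point $z$ is uniform in a grid square with two patches over it. All of our estimates will be uniform in the square and the patches, so they may be applied afresh at any stopping time. We do this without further comment.

\subsection{The Martingale Keeps Moving}

The martingale can stall when the angle between the two patches is small, since they may then agree approximately through many levels. We show that it stalls only for a time which is logarithmic in that angle. Put $K' := 2K+4$ and $L := 2K'+2$, and for $|x| \geq L$ define
\[
\kappa(x) := 1 + \max\Big\{ \log^+ \frac{1}{|\omega^{4j}-1|} \ \Big| \ j \in \Z, \ |j - x| \leq 2K'+1 \Big\}.
\]

\begin{lemma} \label{lem: moving}
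If $X_0 = x$ with $|x| \geq L$, then the first time $t$ at which $|X_t - x| \geq 1$ has expectation at most $C\kappa(x)$.
\end{lemma}

\begin{proof}
It is enough to prove the following, and then iterate: if $|X_0 - x| < 1$ then, with probability at least an absolute constant, $|X_t - X_0| \geq 2$ for some $t \leq C\kappa(x)$. Say that $z$ has \emph{moved by level $\ell$} if $|D_{\ell'}(z) - X_0| > K+2$ for some $\ell' \in [\ell,n]$. By \eqref{eq: X and D}, it suffices to show that a fixed proportion of $Q$ has moved by some level $\ell \geq n - C\kappa(x)$.

\emph{Step 1: locked pairs.} Call a pair of tiles $[p,e,\chi]$, $[p',e',\chi']$ of the same level \emph{fat} if their intersection has at least $1/C_1$ of the area of either. The \emph{shape} of the pair is $(\chi,\chi',u,v)$, where $u := e'/e$ and $v := (p'-p)/e$. The shapes of fat pairs form a compact space. Call a fat pair \emph{locked} if $|W_t(z)| \leq K'$ for all $t$ and all generic $z$ in the intersection, and let $\mc{A}$ be the set of locked shapes.

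If $|W_t(z)| > K'$ at one generic point, then the same holds on a small disc, and continues to do so after a small change of shape. So $\mc{A}$ is compact. By Lemma \ref{lem: rigidity} a locked pair has a common descendant. It follows that $\mc{A}$ is countable, and that $u \in \omega^{-W}i^\Z$ for each locked shape, where $W$ is the drift at the common descendant. Here $W$ is even and $|W| \leq K'$, so also $u \in 5^{-K'}\Z[i]$.

For $\delta > 0$, let $\mc{A}_\delta$ be the set of fat shapes $(\chi,\chi',u,v)$ with $|u-u_0| < \delta$ and $|v-v_0| < \delta$ for some $(\chi,\chi',u_0,v_0) \in \mc{A}$. By compactness there are $t(\delta)$ and $r(\delta) > 0$ with the following property. For any fat pair with shape outside $\mc{A}_\delta$, we have $\max_{t \leq t(\delta)} |W_t| > K'$ on a proportion at least $r(\delta)$ of the intersection.

\emph{Step 2: obstructed tiles.} Let $\tau \subseteq Q$ be a descendant of the first patch, of level $\ell$. It forms a fat pair with at least one descendant $\tau'$ of the second. Call $\tau$ \emph{$\delta$-obstructed} if some such pair has shape in $\mc{A}_\delta$ and has index difference $D$ satisfying $|D - X_0| \leq K+2$. If $\tau$ is not $\delta$-obstructed, then a proportion at least $r(\delta)/C_1$ of it has moved by level $\ell - t(\delta)$. Indeed, take any fat pair containing $\tau$. Either $|D - X_0| > K+2$ already, or the shape lies outside $\mc{A}_\delta$ and the drift exceeds $K' = 2K+4$ in modulus on the set supplied by Step 1.

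For a $\delta$-obstructed tile we have $u \in \omega^{-D}i^\Z$. So $u/u_0$ is within $\delta$ of $1$ and belongs to
\[
\mc{R} := \{\omega^{-j} i^s \mid j,s \in \Z, \ |j - X_0| \leq 2K'\}.
\]
Distinct elements of $\mc{R}$ are separated by an absolute constant, and $1 \notin \mc{R}$. We shall choose a small absolute constant $\delta$, so that at most one element of $\mc{R}$ is within $\delta$ of $1$, and then a much smaller absolute constant $\theta_0 \leq \delta$.

If no element of $\mc{R}$ is within $\theta_0$ of $1$, then no tile is $\theta_0$-obstructed. We are then finished, by taking for $\tau$ a descendant of level $n-6$ containing the centre of $Q$.

\emph{Step 3: small angles.} Suppose instead that $\rho \in \mc{R}$ has $\theta := |\rho - 1| < \theta_0$. Choose $k$ with $1 \leq \theta\lambda^k < \lambda$, and put $\ell := n-k$. Since $|\rho^4 - 1| \leq 4\theta$, we have $k \leq C\kappa(x)$. Also $k$ is as large as we please if $\theta_0$ is small. The descendants of level $\ell$ which meet the boundary of $Q$ then cover at most a quarter of it. So it remains to show that the $\delta$-obstructed tiles of level $\ell$ also cover at most a quarter.

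Let $\tau = [p,e,\chi]$ be such a tile, with $u,v,u_0,v_0$ as above, so that $u = \rho u_0$. As both members of the pair are lattice tiles, $p/e$ and $(p/e + v)/u$ lie in $\Z[i]$. Multiplying the second by $u_0$ and subtracting the first gives
\[
(\rho^{-1}-1)\,p/e + v/\rho \in 5^{-K'}\Z[i].
\]
Let $\mc{V}$ be the union of the cosets $5^{-K'}\Z[i] + i^s v_0$, over $s \in \Z$ and all $v_0$ occurring in $\mc{A}$. This set is closed, countable and periodic. If $\tau$ has index $m$ then $e \in \lambda^\ell\omega^m i^\Z$, and we conclude that $\tau$ is contained in
\[
Y_m := \{z \in Q \mid \operatorname{dist}(\Phi_m(z), \mc{V}) \leq C\delta\}, \qquad \text{where } \Phi_m(z) := \frac{(\rho^{-1}-1)z}{\lambda^\ell\omega^m}.
\]

The similarity $\Phi_m$ takes $Q$ to a square whose side lies in $[1,\lambda)$. Cut $Q$ into $\lceil 1/\delta \rceil^2$ equal small squares. Since $\mc{V}$ is a closed periodic null set, those which meet $Y_m$ cover a proportion at most $\beta(\delta)$ of $Q$, where $\beta$ depends only on $\mc{V}$ and $\beta(\delta) \to 0$ as $\delta \to 0$. Each small square is covered by a bounded number of descendants of size comparable to its own. If $\theta_0$ is small enough in terms of $\delta$, their level is at least $\ell + k/2$. So by Lemma \ref{lem: walk},
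\[
\Prob(z \in Y_m \text{ and } m_\ell(z) = m) \leq C\beta(\delta)/\sqrt{k}.
\]
By the same lemma and Chebyshev's inequality, $|m_\ell - \overline{m}(Q)| > R\sqrt{k}$ has probability at most $CR^{-2}$, for any $R \geq 1$. Summing over the other values of $m$, the obstructed tiles cover a proportion at most $CR^{-2} + CR\beta(\delta)$ of $Q$. This is below $1/4$ if we choose $R$ large and then $\delta$ small.
\end{proof}

\subsection{The Coalescence Theorem}

The number $\omega^4$ is algebraic, has modulus one and is not a root of unity. Baker's theorem \cite[Theorem 3.1]{Bak75} therefore gives a constant $B \geq 1$ such that
\begin{equation} \label{eq: Baker}
|\omega^{4j}-1| \geq C^{-1} j^{-B} \quad \text{for all } j \geq 1.
\end{equation}
We use this to show that the stalls are too rare to slow the martingale down.

\begin{lemma} \label{lem: exit}
Let $L \leq a < X_0 < b$. The time taken for $(X_t)$ to leave $(a,b)$ has expectation at most $C(b-a+1)(b-a+\log b)$. The probability that it leaves through the upper end is at most $(X_0 - a + 2K)/(b-a+2K)$.
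\end{lemma}

\begin{proof}
Let $s_0 := 0$, and let $s_{r+1}$ be the first time after $s_r$ at which $X$ differs from $Y_r := X_{s_r}$ by at least $1$. Stop when $Y_r$ leaves $(a,b)$. By Lemma \ref{lem: moving} these times are finite, and $(Y_r)$ is a martingale whose steps have modulus between $1$ and $2K+1$.

For $y \in \frac{1}{2}\Z$ within $1/4$ of $(a,b)$, the submartingale $|Y_r - y|$ is bounded by $b-a+2K+2$. It increases by at least $1/2$ at each step taken from a point within $1/4$ of $y$. So the expected number of such steps is at most $C(b-a+1)$. Applying Lemma \ref{lem: moving} to each step, the expected exit time is at most
\[
C(b-a+1) \sum_{j \in I} \Big(1 + \log^+ \frac{1}{|\omega^{4j}-1|}\Big),
\]
where $I$ is the set of positive integers within $2K'+2$ of $(a,b)$.

If $j < j'$ both satisfy $|\omega^{4j}-1| < \eta$, then $|\omega^{4(j'-j)}-1| < 2\eta$. By \eqref{eq: Baker}, the number of such $j$ in $I$ is at most $1 + C(b-a+1)\eta^{1/B}$, and there are none if $\eta < C^{-1}b^{-B}$. Integrating with respect to $d\eta/\eta$ bounds the sum by $C(b-a+\log b)$. The last statement follows from optional stopping.
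\end{proof}

\begin{theorem} \label{thm: coalescence}
Consider two patches over a grid square $Q$ of level $n$.
\begin{enumerate}
\item[(a)] For each $A > 0$ there is $c(A) > 0$ such that, for all integers $s$ which are sufficiently large in terms of $A$, if $|D_n| \leq A\sqrt{s}$ on $Q$ then
\[
\Prob(\tau_{n-s} = \tau'_{n-s}) \geq c(A).
\]
\item[(b)] There is an absolute function $\eta(s)$, tending to zero as $s \to \infty$, such that for all $\ell \leq n$
\[
\Prob\big(D_{\ell'} = 0 \text{ for some } \ell' \in [\ell,n], \text{ but } \tau_{\ell-s} \neq \tau'_{\ell-s}\big) \leq \eta(s).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Say that the patches have \emph{merged at time $t$} if $Q_t(z)$ lies in a common descendant of level at least $n-2t$. Their tiles at $z$ then agree at all lower levels. We claim that there are absolute constants $t_0$ and $p_0 > 0$ such that
\begin{equation} \label{eq: merge}
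|X_0| \leq L \quad \Longrightarrow \quad \Prob(\text{merged at time } t_0) \geq p_0.
\end{equation}
To see this, take a descendant $\tau \subseteq Q$ of the first patch of level $n-6$, and an overlapping descendant $\tau'$ of the second of the same level. Their index difference $D$ is bounded. The pair has $u \in \omega^{-D}i^\Z$, while $v$ is a bounded element of $\Z[i] + u\Z[i] \subseteq 5^{-|D|}\Z[i]$. So only finitely many shapes occur. By Proposition \ref{prop: coincidence} there is a common descendant of bounded depth, and it contains a grid square of level $n - 2t_0$ for some absolute $t_0$. This proves \eqref{eq: merge}.

Note that $X$ cannot jump over the interval $[-L,L]$, and that Lemma \ref{lem: exit} also applies to $-X$, by exchanging the patches.

(a) We may assume that $L < X_0 \leq R := A\sqrt{s} + K$. Let $J$ be a large integer, put $w := R/J$, and let $s$ be large in terms of $A$ and $J$. From a value $x \in (L,R]$, wait until $X$ leaves the interval $(\max(x-w,L),\, x+w)$. By Lemma \ref{lem: exit} it leaves through the lower end with probability at least $1/3$, and the expected time is at most $Cw^2$. So, with probability at least $1/6$, it leaves through the lower end within time $6Cw^2$. After at most $J$ such successes it has entered $[-L,L]$, and the time taken is at most $6CR^2/J$. This is at most $s/4$ if $J$ is large in terms of $A$. By \eqref{eq: merge}, we may take $c(A) = 6^{-J}p_0$.

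(b) If $D_{\ell'}(z) = 0$ with $\ell' \geq \ell$ then, by \eqref{eq: X and D}, $X$ enters $[-L,L]$ at some time $t$ with $n - 2t \geq \ell$. Restarting at the first entry, it suffices to show that the merging time is tight, uniformly over pairs of patches with $|X_0| \leq L$.

Run for time $t_0$. With probability at least $p_0$ the patches have merged, and in any case $|X| \leq L + 2Kt_0$. By Lemma \ref{lem: exit} applied to $(L,b)$, with $b$ large, the probability that $X$ then fails to return to $[-L,L]$ within a further time $T$ is at most $C/b + Cb^2/T$. So these return times are uniformly tight. Each return gives another chance $p_0$ of merging, and the result follows.
\end{proof}

\section{The Spectrum of the Pinwheel Tilings} \label{sec: spectrum}

In this section we fix $0 < \eps < 1/4$, and $N$ tends to infinity through even integers. So $\Delta_N$ is a lattice tile of index $0$. We now write $\Prob$ for normalised area on $\Delta_N$, and $\tau_\ell(z)$ and $m_\ell(z)$ refer to the descendants of $\Delta_N$. Terms $o(1)$ may depend on $\eps$, and on the level $k$ and function $F$ appearing below.

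\subsection{Periodic Approximations}

\begin{proposition} \label{prop: periodic}
There are a constant $c_\eps > 0$ and integers $q = q_N \to \infty$, with $q \leq 5^{\eps N}$, for which the following holds. For each $k \geq 0$ and all large $N$, there is a tiling $\mf{P}$ by tiles of level $k$, and a union $Z$ of its tiles, such that:
\begin{enumerate}
\item $\mf{P}$ and $Z$ are invariant under translation by $q\Z[i]$;
\item $Z$ has density $\zeta \geq c_\eps$;
\item the union $Z'$ of those tiles in $Z$ which are not descendants of $\Delta_N$ satisfies
\[
\Prob(Z') \leq \zeta/(4C_1) + o(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A$ be a large absolute constant, chosen below. Let $n$ be the largest even integer with $n \leq \eps N$, and let $m$ be the least even integer with $m \geq A\sqrt{N}$. Put
\[
e^\pm := \varphi^{(n \pm m)/2}\,\bar{\varphi}^{(n \mp m)/2}, \qquad q := 2 \cdot 5^{(n+m)/2}.
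\]
Tile the plane by the translates under $2\Z + i\Z$ of the rectangle formed by $[0,1,1]$ and $[2+i,-1,1]$, and multiply by $e^\pm$. This gives tilings $\mf{P}^\pm$ by lattice tiles of level $n$ and index $\pm m$. Both are invariant under $q\Z[i]$. Denote their descendants at $z$ by $\tau^\pm_\ell(z)$, with indices $m^\pm_\ell(z)$.

Let $\mf{P}$ consist of the descendants of $\mf{P}^+$ of level $k$, and let $Z$ be the union of the common descendants of $\mf{P}^+$ and $\mf{P}^-$ of level $n/2$. Then (1) holds. The ratio $2m/\sqrt{n/2}$ is bounded in terms of $A$ and $\eps$. So Theorem \ref{thm: coalescence}(a), applied with $s = n/2$ in every grid square of level $n$, gives (2).

Let $G := \{z \in \Delta_N \mid |m_n(z)| \leq m\}$. We first show that
\begin{equation} \label{eq: range}
\Prob(Z \setminus G) \leq CA^{-2}\zeta + o(1).
\end{equation}
Put $n' := n + 2m$. Since $q/\lambda^{n'} \to 0$, the set $Z$ covers a proportion $\zeta + o(1)$ of every tile of level $n'$. By Lemma \ref{lem: walk}, the descendants of $\Delta_N$ of level $n'$ with $|m_{n'}| > m/2$ cover a proportion at most $CN/m^2 \leq CA^{-2}$ of it. By the same lemma, $\Prob(|m_n - m_{n'}| > m/2) \leq C/m = o(1)$. This proves \eqref{eq: range}.

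Now let $z \in Z \cap G$ be generic. Then
\[
m^-_n(z) \leq m_n(z) \leq m^+_n(z), \qquad m^-_{n/2}(z) = m^+_{n/2}(z).
\]
The differences $m_\ell - m^\pm_\ell$ are even, and change by at most $2$ from one level to the next. So one of them vanishes at some level in $[n/2,n]$. Moreover $\tau^+_k(z) = \tau^-_k(z)$. The grid squares of level $n$ inside $\Delta_N$ cover all but $o(1)$ of it. Applying Theorem \ref{thm: coalescence}(b) in each, for both choices of sign, gives
\[
\Prob(Z' \cap G) \leq 2\eta(n/2 - k) + o(1) = o(1).
\]
Together with \eqref{eq: range}, this proves (3) once $A$ is large enough.
\end{proof}

\subsection{Spectral Measures of Periodic Functions}

With $q = q_N$ as above, define
\[
d_N(\xi) := \min_{j \in \Z_{\geq 0}} \big|\, |\xi| - \sqrt{j}/q \,\big|, \qquad \Sigma_N := \{\xi \mid d_N(\xi) \leq N\lambda^{-N}\}.
\]
The function $d_N$ is $1$-Lipschitz, and vanishes on every rotated copy of the dual lattice $q^{-1}\Z[i]$. Put $r := \lambda^N/\sqrt{N}$, and let $\Delta_N^-$ be the triangle of points of $\Delta_N$ at distance at least $r$ from its boundary. We use the coordinates $(z,g)$ of \eqref{eq: coordinates} at level $N$.

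\begin{lemma} \label{lem: localisation}
Let $P_N$ be uniformly bounded measurable functions on $\C \times \mathrm{O}(2)$ which are $q\Z[i]$-periodic in the first variable. Let $H(z,g) := \mathbf{1}_{\Delta_N^-}(z)P_N(z,g)$, and define $h_N \in L^2(\Omega,\mu)$ by $h_N(\mf{T}) := H(z,g)$. Then $\sigma_{h_N}(\C \setminus \Sigma_N) \to 0$.
\end{lemma}

\begin{proof}
If $\mf{T}$ has coordinates $(z,g)$ with $z \in \Delta_N^-$, and $|v| < r$, then $\mf{T}-v$ has coordinates $(z + g^{-1}v, g)$. So for $|v| < r$,
\[
\langle U_v h_N, h_N\rangle = \frac{1}{|\Delta_N|}\iint H(z+g^{-1}v,g)\,\overline{H(z,g)}\,dz\,dg = \int e^{2\pi i\xi\cdot v}\,d\nu(\xi).
\]
Here $\nu$ is the average over $g$ of the image under $g$ of the measure $|\Delta_N|^{-1}|\widehat{H}(\xi,g)|^2\,d\xi$, the Fourier transform being taken in the first variable.

Put $\delta := N\lambda^{-N}/3$, so that $r\delta \to \infty$. We claim that $\nu\{d_N > \delta\} \to 0$. Let $J := \lfloor r/q \rfloor$, and consider the vectors $y = q(j_1 + ij_2)$ with $0 \leq j_1,j_2 < J$. By periodicity, $H(\cdot + y,g)$ and $H(\cdot,g)$ differ only on a set of area at most $Cr\lambda^N = o(|\Delta_N|)$. Averaging over $y$ and applying Plancherel's theorem gives
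\[
\frac{1}{|\Delta_N|}\int |1 - \Psi(\xi)|^2\,|\widehat{H}(\xi,g)|^2\,d\xi = o(1)
\]
uniformly in $g$, where $\Psi(\xi)$ is the average of $e^{2\pi i\xi\cdot y}$. If $\xi$ is further than $\delta$ from $q^{-1}\Z[i]$, then summing a geometric series gives $|\Psi(\xi)| \leq C/(Jq\delta) = o(1)$. The claim follows.

Finally, let $w$ be a probability density on the plane whose Fourier transform is supported in the open unit disc, and put $w_r(\xi) := r^2w(r\xi)$. Then $\sigma_{h_N} * w_r = \nu * w_r$, since these measures have the same Fourier transform. All but $o(1)$ of the mass of $w_r$ lies within $\delta$ of the origin, and the total masses of $\sigma_{h_N}$ and $\nu$ are bounded. Hence
\[
\sigma_{h_N}\{d_N > 3\delta\} \leq (\sigma_{h_N} * w_r)\{d_N > 2\delta\} + o(1) \leq \nu\{d_N > \delta\} + o(1) = o(1). \qedhere
\]
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{theorem} \label{thm: main}
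For every $f \in L^2(\Omega,\mu)$, the spectral measure $\sigma_f$ is carried by $\mc{L}$. If $f$ has mean zero, then $\sigma_f$ vanishes on every Borel set of zero one-dimensional Hausdorff measure. So, apart from the constants, the spectrum is purely singular continuous, and of Hausdorff dimension exactly one.
\end{theorem}

\begin{proof}
We shall show that every $f \in L^2(\Omega,\mu)$ satisfies
\begin{equation} \label{eq: main}
\liminf_{N \to \infty} \|E(\Sigma_N)f\|^2 \geq \tfrac{1}{4}c_\eps\|f\|^2.
\end{equation}
The sets $\Sigma_N$ and the constant $c_\eps$ do not depend on $f$. So by Subsection \ref{subsec: hull} we may assume that $f(\mf{T}) = F(\pi_k(\mf{T}))$, with $F$ bounded. In the coordinates of level $N$ we then have $f = F(g(\tau_k(z)-z))$. For every tile $\tau$ of level $k$,
\begin{equation} \label{eq: tile mean}
\frac{1}{|\tau|}\int_\tau \int_{\mathrm{O}(2)} |F(g(\tau - z))|^2\,dg\,dz = \|f\|^2,
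\end{equation}
since this integral depends only on the congruence class of $\tau$.

Take $\mf{P}$, $Z$ and $Z'$ from Proposition \ref{prop: periodic}, and let $\tau^+_k(z)$ be the tile of $\mf{P}$ containing $z$. Define $h_N$ as in Lemma \ref{lem: localisation}, with
\[
P_N(z,g) := \mathbf{1}_Z(z)\,F\big(g(\tau^+_k(z)-z)\big).
\]
Points within $2r$ of the boundary of $\Delta_N$ contribute $o(1)$ to all of the integrals below, and $\Prob(Z) = \zeta + o(1)$. So by \eqref{eq: tile mean}, $\|h_N\|^2 = \zeta\|f\|^2 + o(1)$.

The set $Z \setminus Z'$ is a union of tiles on which $h_N$ agrees with $f$, away from the boundary. It therefore contributes $(\zeta - \Prob(Z'))\|f\|^2 + o(1)$ to $\langle f,h_N\rangle$. Each tile in $Z'$ overlaps at most $C_1$ descendants of $\Delta_N$ of level $k$. So by \eqref{eq: tile mean} and the Cauchy--Schwarz inequality, $Z'$ contributes at most $\sqrt{C_1}\,\Prob(Z')\|f\|^2 + o(1)$ in modulus. By Proposition \ref{prop: periodic}(3),
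\[
|\langle f,h_N\rangle| \geq \tfrac{1}{2}\zeta\|f\|^2 - o(1).
\]
On the other hand, Lemma \ref{lem: localisation} gives
\[
|\langle f,h_N\rangle| \leq \|E(\Sigma_N)f\|\,\|h_N\| + o(1) = \sqrt{\zeta}\,\|E(\Sigma_N)f\|\,\|f\| + o(1).
\]
Since $\zeta \geq c_\eps$, this proves \eqref{eq: main}.

Let $\mc{L}_\eps$ be the set of points lying in infinitely many of the $\Sigma_N$. If $f$ is in the range of $E(\C \setminus \mc{L}_\eps)$, then
\[
\|E(\Sigma_N)f\|^2 \leq \sigma_f\Big(\bigcup_{N' \geq N}\Sigma_{N'}\Big) \longrightarrow \sigma_f(\mc{L}_\eps) = 0,
\]
and so $f = 0$ by \eqref{eq: main}. Thus every spectral measure is carried by $\mc{L}_\eps$.

If $\xi \in \mc{L}_\eps$ then, for infinitely many $N$, there is an integer $j$ with
\[
\big|\,|\xi|^2 - j/q_N^2\,\big| \leq (2|\xi|+1)\,N\,5^{-N/2} \leq (q_N^2)^{-1/(5\eps)},
\]
because $q_N^2 \leq 5^{2\eps N}$. So a point lying in $\mc{L}_\eps$ for each $\eps = 1/5, 1/6, \ldots$ belongs to $\mc{L}$. This proves the first statement.

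For the second, ergodicity gives $\sigma_f(\{0\}) = 0$ when $f$ has mean zero. Let $B$ be a Borel set of zero length with $0 \notin B$, and suppose that $h \neq 0$ lies in the range of $E(B)$. Rotations $g$ act on $L^2(\Omega,\mu)$ by a strongly continuous unitary representation, which conjugates $E(B)$ to $E(gB)$. So $g \mapsto \sigma_h(gB)$ is continuous, and it is positive at the identity. But its integral over the rotation group is zero by Fubini's theorem, since $B$ meets each circle about the origin in a null set. Hence $E(B) = 0$.

Finally, the Liouville numbers have Hausdorff dimension zero, so $\mc{L}$ has Hausdorff dimension one.
\end{proof}

\subsection{Diffraction and Decay of Correlations}

Mark finitely many points of $\Delta$, for example its vertices or the control point $(1+i)/2$, and mark the corresponding points of every tile. A \emph{pattern-equivariant decoration} gives each marked point $x$ of a tiling $\mf{T}$ a complex weight $w_\mf{T}(x)$, which depends only on the patch within some fixed distance of $x$, up to rigid motion. For instance, the Euclidean pattern-equivariant $0$-chains of \cite{Wal17} are weightings of this kind. The \emph{diffraction} of the decoration is the Fourier transform $\widehat{\gamma}$ of the autocorrelation of the measure $\sum_x w_\mf{T}(x)\delta_x$. By unique ergodicity it exists and is the same for all $\mf{T} \in \Omega$.

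\begin{corollary} \label{cor: diffraction}
The diffraction of any pattern-equivariant decoration of a pinwheel tiling is carried by $\mc{L}$, and its only possible atom is at the origin. In particular, it has no absolutely continuous component.
\end{corollary}

\begin{proof}
For a real, even, compactly supported continuous function $\psi$, put $f_\psi(\mf{T}) := \sum_x w_\mf{T}(x)\psi(x)$. By Dworkin's argument \cite{Dwo93, BL04}, the spectral measure of $f_\psi$ is $|\widehat{\psi}|^2\widehat{\gamma}$. We may choose $\psi$ so that $\widehat{\psi}$ has no zero in any given disc, and apply Theorem \ref{thm: main}.
\end{proof}

\begin{corollary} \label{cor: decay}
If $f \in L^2(\Omega,\mu)$ satisfies $|\langle U_vf,f\rangle| = O(|v|^{-\alpha})$ for some $\alpha > 1/2$, then $f = 0$.
\end{corollary}

\begin{proof}
For $1 < s < \min(2,2\alpha)$, the $s$-energy of $\sigma_f$ is a constant multiple of $\int |\langle U_vf,f\rangle|^2|v|^{s-2}\,dv$, which is finite. A measure of finite $s$-energy vanishes on sets of Hausdorff dimension less than $s$; see \cite[Chapters 8 and 12]{Mat95}. So $\sigma_f(\mc{L}) = 0$, and $f = 0$ by Theorem \ref{thm: main}.
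\end{proof}

The exponent $1/2$ cannot be lowered. Take a non-constant rotation invariant function on $\Omega$, such as the chirality of the tile at the origin, and project it spectrally to the complement of a small disc about $0$. The result is non-zero, and its spectral measure is rotation invariant. Its correlations are therefore averages of Bessel functions $J_0(2\pi R|v|)$ with $R$ bounded below, and so are $O(|v|^{-1/2})$.

\end{document}
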